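\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\e}{\varepsilon}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\E}{\mathbb E}
\DeclareMathOperator{\dens}{dens}

\title{Harmonic functions on distributional limits\\ of three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider closed triangulated $3$-manifolds $\{M_n\}$, of arbitrary topology, that converge in the sense of Benjamini and Schramm to a simply connected triangulation $X$. We show that a harmonic function of finite energy on $X$ is determined, up to a constant, by its fluxes through finite cuts. In particular, if $X$ is homeomorphic to $\R^3$, then all such functions are constant, and the free and wired uniform spanning forests agree. No packing, curvature, or degree bound is assumed. Three is the only dimension $d\ge2$ in which the first assertion holds.

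It follows that when $X$ has one end, the first Betti number of $M_n$ and the number of its prime summands are sublinear in its size. The main step shows that, up to a small error in von Neumann dimension, the finite cuts of the universal cover of $M_n$ are generated by cuts whose size is bounded independently of $n$.
\end{abstract}

\tableofcontents

\section{Introduction}

Much of the potential theory of random planar triangulations rests on circle packing. Benjamini and Schramm used it to prove that distributional limits of bounded-degree planar graphs are recurrent \cite{BS01}. They also showed that every transient bounded-degree planar graph carries a non-constant harmonic function of finite energy \cite{BS96}. For simply connected unimodular maps, the existence of such a function is one of the equivalent conditions that separate the hyperbolic case from the parabolic one \cite{AHNR18}.

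Benjamini and Curien \cite{BC11} and Lee \cite{Lee18} carried parts of this theory to higher dimensions by assuming that the graphs can be packed in $\R^d$. For $d\ge3$, that is a strong geometric assumption which topology does not supply. Even triangulations of the $3$-sphere can have expanders as their dual graphs \cite{ALSY25}.

Here we determine, from topology alone, the harmonic functions of finite energy on simply connected limits of $3$-manifolds. They all come from the ends of the limit. Thus the phenomenon that characterizes hyperbolic planar triangulations has no three-dimensional counterpart, although nonamenable limits are plentiful.

\medskip\noindent
{\bf Energy, flux, and ends.}
A \emph{triangulated $d$-manifold} is a connected, locally finite simplicial complex homeomorphic to a $d$-manifold without boundary. Graph-theoretic terms refer to its $1$-skeleton $(V,E)$. The \emph{energy} of $u:V\to\R$ is $\sum_{\{x,y\}\in E}(u(x)-u(y))^2$. A \emph{cut} is a set $A\subseteq V$ whose edge boundary $\delta A$ is finite, and the \emph{flux} of $u$ through $A$ is
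\[
 \sum_{\{x,y\}\in E:\ x\in A,\ y\notin A}\bigl(u(x)-u(y)\bigr).
\]
We write $\{M_n\}\Rightarrow X$ for distributional convergence when the root is a uniformly random facet. The manifolds $M_n$ may themselves be random. Precise definitions are in Section~\ref{sec:prelim}.

\begin{theorem}\label{thm:main}
Let $\{M_n\}$ be closed triangulated $3$-manifolds with $\{M_n\}\Rightarrow X$, and suppose that $X$ is almost surely simply connected. Then almost surely:
\begin{enumerate}
\item A function of finite energy on $X$ with zero flux through every cut is constant.
\item If $X$ has one end, then every harmonic function of finite energy on $X$ is constant, and the free and wired uniform spanning forests of $X$ coincide.
\end{enumerate}
\end{theorem}

The second assertion follows from the first. In a one-ended graph every cut has a finite side, so a harmonic function has no flux through it. The equality of the two forests is equivalent to the absence of non-constant harmonic functions of finite energy \cite[Thm.~7.3]{BLPS01}.

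Both assertions fail in dimension $2$ and in every dimension $d\ge4$. They also fail in dimension $3$ without simple connectivity; see Section~\ref{sec:examples}.

\begin{remark}[Limits of arbitrary complexes]
Only the limit needs to be a manifold. Suppose that finite $3$-complexes $K_n$ converge to a $3$-manifold $X$. Let $f:K_n\to[0,1]$ be linear on simplices, equal to $1$ at the vertices whose link is a $2$-sphere, and $0$ at the other vertices. Then $\{f\ge1/2\}$ is a compact $3$-manifold with boundary. Only a vanishing fraction of the tetrahedra are truncated or lost, and each truncated one can be retriangulated with $O(1)$ tetrahedra. Attach a collar, double along the boundary, and choose a component with probability proportional to its size. This produces closed manifolds with the same limit $X$.
\end{remark}

\subsection{Betti numbers and prime summands}

Let $|M|$ denote the number of facets of $M$. For a closed $3$-manifold, let $p(M)$ be the number of its prime summands. The bound $b_1(M)\le O(|M|)$ is trivial, and $p(M)\le O(|M|)$ is Kneser's theorem \cite{Kne29}. A local hypothesis makes both quantities sublinear.

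\begin{corollary}\label{cor:betti}
Let $\{M_n\}$ be a deterministic sequence of closed triangulated $3$-manifolds whose distributional limit is almost surely simply connected and one-ended. Then
\[
 b_1(M_n)+p(M_n)=o(|M_n|).
\]
\end{corollary}

For surfaces, local information of this kind does not constrain the number of summands. The $7$-regular triangulation of the plane is a limit of connected sums of linearly many tori. Here is a finite form of the corollary.

\begin{corollary}\label{cor:finite}
For every $\Delta\ge1$, $\e>0$, and $\varphi:\mathbb N\to\mathbb N$, there is an $r$ with the following property. Let $M$ be a closed triangulated $3$-manifold with degrees at most $\Delta$. Suppose that for all but a $1/r$ fraction of the tetrahedra $\sigma$, and every $t\le r$, some subcomplex homeomorphic to a closed $3$-ball lies between $B(\sigma,t)$ and $B(\sigma,\varphi(t))$. Then $b_1(M)+p(M)\le\e|M|$.
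\end{corollary}

\subsection{$\ell^2$-Betti numbers and large cuts}

Theorem~\ref{thm:main}(2) can be viewed as the three-dimensional Singer conjecture for distributional limits. Lott and L\"uck \cite{LL95} computed the $\ell^2$-Betti numbers of a closed $3$-manifold, assuming geometrization. Their result gives the theorem when $X$ is the universal cover of a single closed manifold.

Normalized Betti numbers are known to be continuous under distributional convergence in several settings \cite{Luc94,Ele10,ABB17,ABBG23}. When the $M_n$ are aspherical, Theorem~\ref{thm:main}(2) follows from \cite{LL95} and the approximation method of \cite{Luc94}, and we claim no novelty for that case.

In general, however, the manifolds $M_n$ are connected sums, and their essential spheres may be so large that no bounded neighborhood detects them. One has to show that such spheres contribute nothing to the limit. That is the content of our main technical result, Theorem~\ref{thm:cuts}. Its proof combines the thin cuts of Dicks and Dunwoody \cite{DD89} and the counting argument of Kneser and Dunwoody \cite{Kne29,Dun85} with a local surgery on cuts. It applies in every dimension $d\ge3$ and yields the following statement.

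Say that a group is \emph{admissible} if it is residually finite and has a finite-index subgroup that is a free product of finitely many finitely generated groups, each with vanishing first $\ell^2$-Betti number.

\begin{theorem}\label{thm:general}
Let $d\ge3$, and let $\{M_n\}$ be closed triangulated $d$-manifolds with admissible fundamental groups. Suppose that $\{M_n\}\Rightarrow X$, where almost surely $X$ is simply connected and $H_{d-2}(X;\F_2)=0$. Then almost surely, every function of finite energy on $X$ with zero flux through every cut is constant.
\end{theorem}

Every closed $3$-manifold group is admissible (Section~\ref{sec:proofs}), so this contains Theorem~\ref{thm:main}. By the recent preprint \cite{OAI26}, it also applies to connected sums of aspherical $4$-manifolds with residually finite fundamental groups. We do not use that preprint.

Two natural extensions are not proved here. We do not know whether Theorem~\ref{thm:main} holds for unimodular triangulations that are not distributional limits. Nor do we know whether admissibility can be dropped when $d\ge4$ and $X$ is contractible.

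\subsection{Preliminaries}\label{sec:prelim}

Let $Y$ be a triangulated manifold. We write $\ell^2(E)$ for the square-summable antisymmetric functions on its oriented edges, and $\nabla u$ for the gradient of $u:V\to\R$. Say that $\theta\in\ell^2(E)$ is \emph{closed} if it sums to zero around every triangle. Its flux through a cut $A$ is $\theta(A)=\langle\theta,\nabla\mathbf 1_A\rangle$. Define
\begin{align*}
 \cH_R(Y)&=\{\theta\in\ell^2(E):\ \theta\text{ is closed, and }\theta(A)=0\text{ whenever }|\delta A|\le R\},\\
 \cH(Y)&=\bigcap_{R\ge1}\cH_R(Y).
\end{align*}
When $Y$ is simply connected, the closed elements of $\ell^2(E)$ are precisely the gradients of functions of finite energy. So the conclusion of Theorem~\ref{thm:general} is that $\cH(X)=0$.

A function with finitely supported gradient takes finitely many values, and its level sets are cuts. Hence $\cH(Y)$ is orthogonal to every finitely supported gradient.

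\medskip\noindent
{\bf Distributional limits.}
For a facet $\sigma$, let $B(\sigma,r)$ be the subcomplex induced on the vertices within distance $r$ of $\sigma$. Choose a facet $\sigma_n$ of $M_n$ uniformly. Then $\{M_n\}\Rightarrow X$ means that $(X,\sigma)$ is a random rooted triangulated manifold and that, for every $r$, the rooted isomorphism type of $B(\sigma_n,r)$ converges in law to that of $B(\sigma,r)$. Such a limit is unimodular \cite{BS01,AL07}.

For bounded degrees, rooting at a vertex instead changes the law of the limit only by a positive density. Almost sure statements are therefore unaffected. The universal cover $\wt M_n$ is always rooted at a lift of $\sigma_n$.

\medskip\noindent
{\bf Von Neumann dimension.}
Suppose $(Y,\sigma)$ is unimodular, and let $m(e)$ be the number of facets containing the edge $e$. For an equivariantly defined edge set $S$ and closed subspace $W\subseteq\ell^2(E)$, put
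\[
 \dens(S)=\E\sum_{e\subseteq\sigma}\frac{\mathbf 1_S(e)}{m(e)},\qquad
 \dim W=\E\sum_{e\subseteq\sigma}\frac{\langle P_W\chi_e,\chi_e\rangle}{m(e)}.
\]
Here $P_W$ is the orthogonal projection and $\chi_e$ is a unit vector supported on $e$. We use three standard facts; see \cite{Gab02} and \cite[\S5]{AL07}.
\begin{itemize}
\item If $\dim W=0$, then $W=0$ almost surely.
\item Dimension is continuous along decreasing sequences of subspaces.
\item The elements of $W$ that vanish on $S$ form a subspace of dimension at least $\dim W-\dens(S)$.
\end{itemize}

If $Y=\wt M$ for a fixed closed manifold $M$ with $\Gamma=\pi_1(M)$, then $\dim W=\dim_\Gamma(W)/|M|$, where $\dim_\Gamma$ is the usual von Neumann dimension \cite[Ch.~1]{Luc02}. If a vector is fixed by a finite subgroup $\Lambda\le\Gamma$, then imposing orthogonality to its whole orbit lowers $\dim_\Gamma$ by at most $1/|\Lambda|$.

\section{Large cuts are almost generated by small ones}\label{sec:cuts}

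Throughout this section, $M$ is a fixed closed triangulated $d$-manifold with $d\ge3$, and $\Gamma=\pi_1(M)$. All cuts and cochains live on $\wt M$. Note that $\Gamma$ acts freely on the simplices of $\wt M$.

We identify cochains over $\F_2$ with sets of simplices, and write $+$ for symmetric difference. A \emph{$1$-cocycle} is a set of edges that contains an even number of the edges of each triangle. Since $\wt M$ is simply connected, the finite $1$-cocycles are exactly the sets $\delta A$ with $A$ a cut.

A \emph{$2$-cocycle} is a set of triangles that contains an even number of the faces of each $3$-simplex. The \emph{coboundary} of an edge set $Q$ is the $2$-cocycle formed by the triangles with an odd number of edges in $Q$.

Two edges are \emph{adjacent} if they lie in a common triangle, and two triangles are \emph{adjacent} if they lie in a common $3$-simplex. The connected components of a cocycle under these relations are again cocycles.

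Given integers $s,c\ge1$, call a triangle $\tau$ \emph{$(s,c)$-good} if every connected $2$-cocycle that contains $\tau$ and has at most $s$ triangles is the coboundary of a set of at most $c$ edges. Otherwise, call it \emph{bad}.

\begin{theorem}\label{thm:cuts}
Let $F$ be the number of triangles of $M$, and let $b$ be the number of $\Gamma$-orbits of triangles of $\wt M$ that are not $(s,c)$-good. Then for $R=(s+1)sc$,
\[
 \dim_\Gamma\cH_R(\wt M)\le\dim_\Gamma\cH(\wt M)+\frac{6F}{s}+6b.
\]
\end{theorem}

The point is that $R$ does not depend on $M$. The proof has two parts. First, a counting argument shows that most members of a nested family of cuts run parallel to their successors except at a bounded number of triangles. Second, an indecomposable cut cannot divide into two large portions at these triangles, because each portion could be closed up cheaply. So it differs from a single successor by a small cut.

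\subsection{Thin cuts}

Let $\cB_m$ be the Boolean algebra generated by the cuts with $|\delta A|\le m$. A cut $A\notin\{\emptyset,V\}$ is \emph{thin} if $A\notin\cB_{|\delta A|-1}$. Two cuts $A,B$ are \emph{nested} if one of the sets $A\cap B$, $A\setminus B$, $B\setminus A$, $V\setminus(A\cup B)$ is empty.

\begin{theorem}[{\cite[Thm.~II.2.20]{DD89}}]\label{thm:DD}
If a group $\Gamma$ acts on a connected graph, then there is a $\Gamma$-invariant family $\cE$ of pairwise nested thin cuts, closed under complements, such that for every $m$ the family $\cE_m=\{A\in\cE:|\delta A|\le m\}$ generates $\cB_m$.
\end{theorem}

For nested cuts, $\mathbf 1_A\mathbf 1_B$ is one of $0$, $\mathbf 1_A$, $\mathbf 1_B$, and $\mathbf 1_A+\mathbf 1_B-1$. So the span of the constants and $\{\mathbf 1_A:A\in\cE_m\}$ is an algebra, and it contains the indicator of every member of $\cB_m$. In particular, for closed $\theta\in\ell^2(E)$,
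\begin{equation}\label{eq:span}
 \theta(A)=0\ \text{ for all }A\in\cE_m\quad\Longrightarrow\quad\theta\in\cH_m(\wt M).
\end{equation}

A \emph{cap} for a finite edge set $Q$ is a finite edge set $C$ such that $Q+C$ is a $1$-cocycle.

\begin{lemma}[Surgery]\label{lem:surgery}
Suppose that $A$ is thin and that $Q\subseteq\delta A$ has a cap with at most $k$ edges. Then
\[
 \min\{|Q|,\ |\delta A\setminus Q|\}\le k.
\]
\end{lemma}

\begin{proof}
Let $C$ be the cap and put $Q'=\delta A\setminus Q$. Both $Q+C$ and $Q'+C$ are finite $1$-cocycles, so they equal $\delta A_1$ and $\delta A_2$ for some cuts $A_1,A_2$. Their sum is $\delta A$, hence $A$ is $A_1+A_2$ or its complement. If $|Q|,|Q'|>k$, then $\delta A_1$ and $\delta A_2$ each have fewer than $|Q|+|Q'|=|\delta A|$ edges. This contradicts thinness.
\end{proof}

The case $k=0$ shows that the boundary of a thin cut is connected. Since $\wt M$ is locally finite, it follows that
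\begin{equation}\label{eq:locfin}
 \text{every edge lies in }\delta A\text{ for only finitely many }A\in\cE_m.
\end{equation}

\subsection{Singular triangles}

Fix $m\ge1$. For an edge $\{x,y\}$, the cuts in $\cE_m$ that contain $x$ but not $y$ are nested, so they form a chain under inclusion. The chain is finite by \eqref{eq:locfin}. Given $A\in\cE_m$ and $e=\{x,y\}\in\delta A$ with $x\in A$, let $A^+(e)$ denote the successor of $A$ in this chain, if there is one.

Say that $A$ \emph{splits} a triangle $\tau$ if $A$ contains one or two of its vertices. Then exactly two edges of $\tau$ lie in $\delta A$. Call $\tau$ \emph{singular for $A$} if $A$ splits $\tau$ and no $B\in\cE_m$ with $B\supsetneq A$ contains the same vertices of $\tau$ as $A$ does.

\begin{lemma}\label{lem:singular}
Every triangle is singular for at most six members of $\cE_m$. Moreover, suppose that $A\in\cE_m$ splits $\tau$ and that $\tau$ is not singular for $A$. If $e,e'$ are the edges of $\tau$ in $\delta A$, then $A^+(e)$ and $A^+(e')$ exist and are equal.
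\end{lemma}

\begin{proof}
The vertex set of $\tau$ has six non-empty proper subsets. The cuts in $\cE_m$ that meet $\tau$ in a given one form a finite chain, and $\tau$ is singular only for the largest member of that chain.

If $A$ is not the largest, let $A'$ be the next member. Then $A^+(e)$ exists, and $A\subsetneq A^+(e)\subseteq A'$. Consequently $A^+(e)$ meets $\tau$ in the same vertices as $A$ and $A'$, which forces $A^+(e)=A'$. The same reasoning applies to $e'$.
\end{proof}

Call $A\in\cE_m$ \emph{exceptional} if it has more than $s$ singular triangles, or if one of its singular triangles is bad. The stabilizer $\Gamma_A$ is finite, because it acts freely on $\delta A$.

\begin{lemma}\label{lem:count}
If $A$ ranges over representatives of the $\Gamma$-orbits of exceptional cuts, then
\[
 \sum_A\frac1{|\Gamma_A|}\le\frac{6F}{s}+6b.
\]
\end{lemma}

\begin{proof}
Consider the pairs $(A,\tau)$ in which $\tau$ is singular for $A$. By Lemma~\ref{lem:singular}, they form at most $6F$ orbits, and $\tau$ is bad in at most $6b$ of these. The action on triangles is free. So the orbit of a cut $A$ with $j$ singular triangles, $j'$ of them bad, contributes $j/|\Gamma_A|$ to the first count and $j'/|\Gamma_A|$ to the second. An exceptional cut has $j>s$ or $j'\ge1$.
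\end{proof}

\begin{lemma}\label{lem:next}
Suppose $A\in\cE_m$ is not exceptional and $|\delta A|>R$. Then there is an $A'\in\cE_m$ with $A'\supsetneq A$ and $|\delta(A'\setminus A)|\le R$.
\end{lemma}

\begin{proof}
Put $k=sc$. Form a graph with vertex set $\delta A$ and one edge for each triangle split by $A$. It is connected, since $A$ is thin. Deleting the edges that come from singular triangles leaves at most $s+1$ components. Because $|\delta A|>(s+1)k$, one component $Q\subseteq\delta A$ satisfies $|Q|>k$. By Lemma~\ref{lem:singular}, there is a single cut $A'$ such that $A^+(e)=A'$ for every $e\in Q$. In particular, $Q\subseteq\delta A\cap\delta A'$.

The coboundary of $Q$ consists of triangles that are singular for $A$. There are at most $s$ of these, and all of them are good. Thus each of its at most $s$ connected components is the coboundary of a set of at most $c$ edges. The sum of these sets is a cap for $Q$ with at most $k$ edges.

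Now apply Lemma~\ref{lem:surgery} to $Q\subseteq\delta A$, and again, with the same cap, to $Q\subseteq\delta A'$. Since $|Q|>k$, we obtain
\[
 |\delta A\setminus Q|\le k\qquad\text{and}\qquad|\delta A'\setminus Q|\le k.
\]
Therefore $\delta(A'\setminus A)=\delta A+\delta A'$ has at most $2k\le R$ edges.
\end{proof}

\subsection{The dimension bound}

\begin{proof}[Proof of Theorem~\ref{thm:cuts}]
Fix $m$, and let $W$ consist of those $\theta\in\cH_R(\wt M)$ with zero flux through every exceptional member of $\cE_m$. By Lemma~\ref{lem:count},
\begin{equation}\label{eq:W}
 \dim_\Gamma W\ge\dim_\Gamma\cH_R(\wt M)-\frac{6F}{s}-6b.
\end{equation}

We claim that $W\subseteq\cH_m(\wt M)$. Otherwise, by \eqref{eq:span}, there are $\theta\in W$ and $A_0\in\cE_m$ with $\theta(A_0)\ne0$. Then $A_0$ is not exceptional and $|\delta A_0|>R$. Lemma~\ref{lem:next} provides $A_1\in\cE_m$ with $A_1\supsetneq A_0$ and
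\[
 \theta(A_1)=\theta(A_0)+\theta(A_1\setminus A_0)=\theta(A_0).
\]
Repeating the argument gives an infinite sequence $A_0\subsetneq A_1\subsetneq\cdots$ in $\cE_m$, all with the same non-zero flux. On the other hand, \eqref{eq:locfin} shows that the sets $\delta A_j$ eventually avoid any given finite set of edges. Hence
\[
 |\theta(A_j)|\le\sqrt m\,\Bigl(\sum_{e\in\delta A_j}\theta(e)^2\Bigr)^{1/2}\longrightarrow0,
\]
a contradiction. So \eqref{eq:W} is a lower bound for $\dim_\Gamma\cH_m(\wt M)$, and we finish by sending $m\to\infty$.
\end{proof}

\section{Passing to the distributional limit}

\subsection{Universal covers}

\begin{lemma}\label{lem:covers}
If $\{M_n\}\Rightarrow X$ and $X$ is almost surely simply connected, then $\{\wt M_n\}\Rightarrow X$.
\end{lemma}

\begin{proof}
Fix $r$ and $\e>0$. There is an $r'>r$ such that, with probability greater than $1-\e$, every loop in $B(\sigma,r+1)\subseteq X$ is null-homotopic in $B(\sigma,r')$. The same then holds in $M_n$ for large $n$. On this event, $B(\sigma_n,r+1)$ lifts isomorphically to $\wt M_n$, so the rooted $r$-balls of $M_n$ and $\wt M_n$ agree.
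\end{proof}

\begin{lemma}\label{lem:free}
If $M$ is a closed triangulated manifold and $\pi_1(M)$ is admissible, then $\cH(\wt M)=0$.
\end{lemma}

\begin{proof}
Let $\Gamma=\Gamma_1*\cdots*\Gamma_q$ be a finite-index subgroup with $b_1^{(2)}(\Gamma_j)=0$ for every $j$. It suffices to show that the gradient of any function of finite energy on $\wt M$ is an $\ell^2$ limit of finitely supported gradients.

First consider the Cayley graph of $\Gamma$ with respect to a union of finite generating sets of the factors. Its edges are partitioned into blocks, each a copy of the Cayley graph of some $\Gamma_j$. Every simple cycle lies in one block, so a gradient on a block, extended by zero, is a gradient on the whole graph. The condition $b_1^{(2)}(\Gamma_j)=0$ says that on a block, every square-summable gradient is a limit of gradients of finitely supported functions. Summing over the blocks proves the assertion for the Cayley graph.

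Now fix a vertex $o$ of $\wt M$ and a $\Gamma$-equivariant map $\pi:V(\wt M)\to\Gamma$. If $u$ has finite energy on $\wt M$, then $f(g)=u(go)$ has finite energy on $\Gamma$. Since the action is free and cocompact, composition with $\pi$ is bounded in energy and preserves the property of having a finitely supported gradient. Thus $\nabla(f\circ\pi)$ is a limit of the required kind. So is $\nabla(u-f\circ\pi)$, because $u-f\circ\pi\in\ell^2(V(\wt M))$.
\end{proof}

\subsection{Approximation of kernels}

Let $\cC_R$ be the family of closed, $\{0,\pm1\}$-valued elements of $\ell^2(E)$ whose support is connected, in the sense of Section~\ref{sec:cuts}, and has at most $R$ edges. Membership in $\cC_R$ is a local condition.

An edge in such a support lies in fewer than $R$ triangles, since each of those triangles contains another edge of the support. Exploring the support one edge at a time, we see that the number of elements of $\cC_R$ that are non-zero on a given edge is bounded in terms of $R$ alone.

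On a simply connected complex, $\cC_R$ has the same span as $\{\nabla\mathbf 1_A:|\delta A|\le R\}$. In one direction, decompose $\nabla\mathbf 1_A$ into connected components. In the other, write an element of $\cC_R$ as $\nabla f$ and decompose $f$ into level sets.

Let $\cV$ denote either of the following families of vectors, and put $\cK(Y)=\cV^\perp\subseteq\ell^2(E)$.
\begin{enumerate}
\item[(a)] The boundaries of triangles, together with $\cC_R$. For simply connected $Y$, we have $\cK(Y)=\cH_R(Y)$.
\item[(b)] The boundaries of triangles, together with $\{\nabla\mathbf 1_{\{x\}}:x\in V\}$. Then $\cK(Y)$ is the space of square-summable harmonic $1$-forms.
\end{enumerate}

We will use L\"uck's estimate \cite[\S2]{Luc94}. Suppose that $\Gamma$ is residually finite and that $T$ is a positive operator on $\ell^2(\Gamma)^N$ given by a matrix over $\mathbb Z\Gamma$, with $\|T\|\le K$ and $K\ge2$. Then
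\begin{equation}\label{eq:luck}
 \operatorname{tr}_\Gamma\mathbf 1_{(0,t)}(T)\le\frac{N\log K}{\log(1/t)}\qquad\text{for all }t\in(0,1).
\end{equation}

\begin{lemma}\label{lem:approx}
Let $Y_n$ be $M_n$ or $\wt M_n$, and suppose that $\{Y_n\}\Rightarrow X$. Then
\[
 \limsup_{n\to\infty}\dim\cK(Y_n)\le\dim\cK(X).
\]
If $Y_n=\wt M_n$ and the groups $\pi_1(M_n)$ are residually finite, then $\dim\cK(Y_n)\to\dim\cK(X)$.
\end{lemma}

\begin{proof}
Let $E_D$ be the set of edges whose endpoints both have degree at most $D$, and put $\cK_D=\cK\cap\ell^2(E_D)$. Then
\[
 0\le\dim\cK-\dim\cK_D\le\dens(E\setminus E_D).
\]
As $n\to\infty$, the density on the right converges to its value for $X$, and that value tends to zero as $D\to\infty$. It is therefore enough to prove both statements for $\cK_D$ with $D$ fixed.

Write $v_D$ for the restriction of $v$ to $E_D$, and define an operator on $\ell^2(E_D)$ by
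\[
 T\theta=\sum_{v\in\cV}\langle\theta,v_D\rangle v_D.
\]
It is positive, has integer entries, and has kernel $\cK_D$. Its norm is at most some $K=K(D,R)\ge2$, and its entries are determined by neighborhoods of bounded radius. Consider the measure
\[
 \mu(J)=\E\sum_{e\subseteq\sigma,\ e\in E_D}\frac{\langle\mathbf 1_J(T)\chi_e,\chi_e\rangle}{m(e)}
\]
for $X$, and the corresponding measures $\mu_n$ for $Y_n$. They are supported on $[0,K]$, and their moments are expectations of bounded local functions. Hence $\mu_n\to\mu$ weakly. In particular, $\limsup_n\mu_n(\{0\})\le\mu(\{0\})$, which is the first statement.

For the second, $M_n$ has at most $\binom{d+1}2|M_n|$ edges. By \eqref{eq:luck}, for every $t\in(0,1)$,
\[
 \mu(\{0\})\le\liminf_{n\to\infty}\mu_n([0,t))\le\liminf_{n\to\infty}\mu_n(\{0\})+\binom{d+1}2\frac{\log K}{\log(1/t)}.
\]
Now send $t\to0$.
\end{proof}

\subsection{Proofs of the main results}\label{sec:proofs}

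\begin{proof}[Proof of Theorem~\ref{thm:general}]
By Poincar\'e duality, the compactly supported cohomology of $X$ satisfies
\[
 H^2_c(X;\F_2)\cong H_{d-2}(X;\F_2)=0.
\]
In other words, every finite $2$-cocycle on $X$ is the coboundary of a finite set of edges.

Fix $s\ge1$. Only finitely many connected $2$-cocycles with at most $s$ triangles contain a triangle of the root facet. So we can choose $c$ and $r>s+1$ such that, with probability greater than $1-1/s$, each of them is the coboundary of a set of at most $c$ edges of $B(\sigma,r)$. This event is determined by $B(\sigma,r+1)$. By Lemma~\ref{lem:covers}, it also has probability greater than $1-1/s$ in $\wt M_n$ once $n$ is large.

Put $L=\binom{d+1}3$. Let $F_n$ and $b_n$ be the quantities of Theorem~\ref{thm:cuts} for $M_n$. Then $F_n\le L|M_n|$, and for large $n$ we have $\E[b_n/|M_n|]\le L/s$. Lemma~\ref{lem:free} gives $\cH(\wt M_n)=0$. So Theorem~\ref{thm:cuts}, with $R=(s+1)sc$, yields
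\[
 \limsup_{n\to\infty}\dim\cH_R(\wt M_n)\le\frac{12L}{s}.
\]
Since $R$ is independent of $n$, Lemma~\ref{lem:approx} applies to family (a), and
\[
 \dim\cH(X)\le\dim\cH_R(X)=\lim_{n\to\infty}\dim\cH_R(\wt M_n)\le\frac{12L}{s}.
\]
As $s$ was arbitrary, $\cH(X)=0$ almost surely.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $d=3$, the condition $H_{d-2}(X;\F_2)=0$ follows from simple connectivity. It remains to check that every closed $3$-manifold group is admissible. Here we use Perelman's geometrization theorem (see \cite{MT14}), which makes the following two results unconditional.
\begin{itemize}
\item The fundamental group of a closed $3$-manifold is residually finite \cite{Hem87}.
\item All $\ell^2$-Betti numbers of a closed orientable aspherical $3$-manifold vanish \cite[Thm.~0.1]{LL95}.
\end{itemize}
After passing to a cover of degree at most two, the manifold is orientable. Its group is then the free product of the groups of its prime summands. Each summand is aspherical, or has finite or infinite cyclic fundamental group. In all three cases the first $\ell^2$-Betti number is zero.
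\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:betti}]
Use family (b). By Theorem~\ref{thm:main}(2), we have $\cK(X)=0$. Applying the first part of Lemma~\ref{lem:approx} to $M_n$ and to $\wt M_n$ gives
\[
 b_1(M_n)=o(|M_n|)\qquad\text{and}\qquad b_1^{(2)}(\pi_1(M_n))=o(|M_n|).
\]
A free product of $p$ non-trivial groups $\Gamma_j$ has first $\ell^2$-Betti number at least
\[
 p-1-\sum_{j=1}^p\frac1{|\Gamma_j|}\ge\frac p2-1;
\]
see \cite[Thm.~1.35]{Luc02}. By the Poincar\'e conjecture, prime summands other than $S^3$ have non-trivial fundamental groups. Finally, $|M_n|\to\infty$ because $X$ is infinite. Hence $p(M_n)=o(|M_n|)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
Otherwise there is a counterexample $M_r$ for every $r$. The degree bound lets us pass to a subsequence with a distributional limit $X$, which is a triangulated $3$-manifold. For each fixed $t$ the hypothesis is local, so almost surely every compact subset of $X$ lies in a $3$-ball. Thus $X$ is contractible, and therefore one-ended. This contradicts Corollary~\ref{cor:betti}.
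\end{proof}

\subsection{The hypotheses are necessary}\label{sec:examples}

Let $P$ be the $7$-regular triangulation of the plane. Its automorphism group is residually finite, so $P$ is a distributional limit of closed triangulated surfaces $\Sigma_n$. Since $P$ is transient, it has a non-constant harmonic function of finite energy \cite{BS96}. The same is true of every bounded-degree graph roughly isometric to $P$ \cite{Soa93}.

\begin{example}[Dimension two]
The limit $P$ is simply connected and one-ended, so Theorem~\ref{thm:main} fails for $d=2$.
\end{example}

\begin{example}[Products]
For $d\ge3$, triangulate $\Sigma_n\times S^{d-2}$ by barycentrically subdividing the product cell structure. The limit $P\times S^{d-2}$ is roughly isometric to $P$, so it is one-ended and has a non-constant harmonic function of finite energy. For $d\ge4$ it is simply connected, and Theorem~\ref{thm:main} fails in those dimensions. For $d=3$, the example shows that simple connectivity cannot be omitted.
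\end{example}

\end{document}
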